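# Plectic mixed Hodge structures on the cohomology of Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Betti cohomology complex of every Shimura variety lifts canonically to the derived category of mixed plectic Hodge structures, as the programme of Nekovář and Scholl predicts. For constant coefficients, and for all coefficients in the abelian type case, the lift refines Deligne's mixed Hodge structure.

## 1. Introduction

Let $\mathcal G$ be the Tannakian group of real mixed Hodge structures. For a finite set $I$, Nekovář and Scholl [NS1, §16] define the category of *mixed plectic Hodge structures* as $\mathrm{MHS}^I=\mathrm{Rep}_{\mathbb R}(\mathcal G^I)$. An object has a partial weight filtration $W^i$ and a partial Hodge filtration $F_i$ for each $i\in I$. Restriction to the diagonal gives an ordinary mixed Hodge structure.

The Hodge-theoretic side of their programme predicts such a structure on the cohomology of a Shimura variety whose group is a restriction of scalars from a totally real field $F$, with $I$ the set of real places. Plectic absolute Hodge cohomology requires the structure on the complex $R\Gamma$ itself.

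**Previous results.** In the pure case, that is, for compact varieties and for $L^2$-cohomology, the structure comes from the Künneth formula for $(\mathfrak g,K)$-cohomology; see [NS1], [Wu, §1], and [Fo] for a Kähler version. In the mixed case with $F\ne\mathbb Q$, to my knowledge only Hilbert modular varieties have been treated. Nekovář and Scholl [NS2] construct the structure on their cohomology groups, and Wu [Wu] obtains a plectic weight filtration from partial Frobenius. Both use the explicit description of that cohomology. For the Galois side of the programme see [DS], [LH], [JP].

**Setting.** Let $G$ be a simply connected semisimple $\mathbb Q$-group with no $\mathbb Q$-factor of compact type, whose symmetric space $X=G(\mathbb R)/K$ is Hermitian. Let $o\in X$ be the base point, and write $G_{\mathbb R}=\prod_{i\in I}G_i$ with $G_i$ simple. Let $\Gamma$ be a neat congruence subgroup and $Y=\Gamma\backslash X$.

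A *coefficient system* is a finite-dimensional real representation $V$ of $G(\mathbb R)$ with a real Hodge decomposition $V_{\mathbb C}=\bigoplus V^{p,q}$, where $p,q\in\mathbb Z^I$ and $p+q=w(V)$ is constant. We require $\mathfrak g\otimes V\to V$ to respect types, where $\operatorname{Lie}G_i$ has its usual types in the $i$-th coordinate.

**Theorem A.** *The complex $R\Gamma(Y,V)$ has a canonical lift to $D^b(\mathrm{MHS}^I)$, with the following properties.*

1. *The lift is functorial for pullback and trace along the maps $\Gamma'\backslash X\to\Gamma\backslash X$ given by elements of $G(\mathbb R)$ with rational image in $G^{\rm ad}$. In particular it is Hecke equivariant.*
2. *$F_i^pH^n(Y,V_{\mathbb C})$ consists of the classes of closed automorphic differential forms of Hodge degree at least $p$ in the $i$-th factor.*
3. *The map $H^n_{(2)}(Y,V)\to H^n(Y,V)$ is a morphism in $\mathrm{MHS}^I$.*

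Say that $V$ is of *Kuga type* if each constituent of $V_{\mathbb C}$ occurs in some $\Lambda^lH^\vee$, where $H$ is a rational symplectic representation of $G$ inducing a holomorphic map from $X$ to Siegel space. Up to constant twists, $H^n(Y,V)$ is then a sum of summands of the cohomology of abelian schemes over $Y$. It therefore carries Deligne's mixed Hodge structure. Constant coefficients are always of Kuga type. So are all coefficients on Shimura varieties of abelian type [D2, §2.3].

**Theorem B.** *The diagonal Hodge filtration on $H^n(Y,V)$ is the usual one. If $V$ is of Kuga type, the diagonal mixed Hodge structure is Deligne's.*

The components of any Shimura variety are finite quotients of varieties $Y$, and its Hecke correspondences are assembled from the maps in (1). So both theorems apply to all Shimura varieties, including those of exceptional type. Grouping the factors by places of $F$ is restriction along a partial diagonal.

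A plectic structure is determined by its total weight filtration and the $F_i$ [BHK]. So for $V$ of Kuga type, Theorem B and (2) characterize the structure on $H^n$. In classical terms, the unipotent operator on $\mathrm{Gr}^WH^n$ that encodes the extensions in Deligne's real mixed Hodge structure is a product of commuting operators, the $i$-th of which changes only $(p_i,q_i)$.

For $V$ not of Kuga type I do not prove that the diagonal weight filtration is Saito's. Nothing is claimed about the $\ell$-adic conjecture.

**Method.** We build the partial weight filtrations by induction over the boundary strata, without computing any cohomology group. By Franke's theorems, automorphic forms are an extension of boundary terms by square-integrable forms. We show that this extension lifts uniquely to multifiltered complexes. The lift exists because of a weight estimate for *every nonempty subset* of $I$, which comes from the local inequality of §4.

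Throughout, derived categories are stable $\infty$-categories and limits are homotopy limits. We work over $\mathbb C$ until the end of §6, and we index weight filtrations relative to $w(V)$.

## 2. Hodge complexes and a lifting lemma

### 2.1. A model for $D^b(\mathrm{MHS}^I_{\mathbb C})$

We use a variant of Beilinson's Hodge complexes [Be]. Let $\Pi$ be the poset
$$\cdots\to f^{p+1}\to f^p\to\cdots\to b_+\leftarrow b_0\to b_-\leftarrow\cdots\leftarrow\bar f^q\leftarrow\bar f^{q+1}\leftarrow\cdots$$
and let $\mathcal Z=\mathrm{Fun}(\Pi^I,\mathrm{Vect})$. A space with filtrations $F_i,\bar F_i$ gives an object of $\mathcal Z$: at a vertex, intersect the filtration steps named by its coordinates. Let $O(p,q)$ be the object given by a line of type $(p,q)$.

For $T\subset I$, let $\mathrm{Fil}^T\mathcal D$ be the category of objects of $\mathcal D$ with a finite increasing $\mathbb Z^T$-filtration $W$. The graded pieces $\mathrm{Gr}_k$ are total cofibres. We write $|k|=\sum k_i$.

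**Lemma 2.1.** *The functor $D^b(\mathrm{MHS}^I_{\mathbb C})\to\mathrm{Fil}^ID^b(\mathcal Z)$ is fully faithful. Its image contains every object whose $\mathrm{Gr}_k$ are finite iterated extensions of shifts of $O(p,q)$ with $p+q=k$.*

*Proof.* The functor is defined because Deligne's bigradings split the filtrations functorially. The simple objects are the lines $\mathbb C(p,q)$, and it suffices to compare Ext groups between them. By the Künneth formula on both sides we may assume $|I|=1$. In the target,
$$R\mathrm{Hom}(\mathbb C(p,q),N)=\mathrm{fib}\big(F^pW_{p+q}N\oplus\bar F^qW_{p+q}N\to W_{p+q}N\big).$$
This is the standard complex computing Ext of complex mixed Hodge structures. ∎

### 2.2. Multicomplexes

Let $S$ be a finite set of positive integers. An *$S$-complex* is an object of $\mathcal Z$ with the following finite gradings for each $i\in I$:

- a *block degree* for each $j\in S$;
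- a *Hermitian degree*;
- a *weight* $\mathrm{wt}_{ij}$ for each $j\in S$.

It has a differential which preserves the weights and is a sum of components, each raising exactly one degree by one.

For $T\subset I$, define an abelian category in the same way, but omit the Hermitian degrees at $i\in T$. Let $\mathcal D_T(S)$ be its bounded derived category. Thus $S$-complexes form the heart of $\mathcal D_\emptyset(S)$. There are two kinds of exact functors.

- For $T\subset T'$, the functor $\mathcal D_T(S)\to\mathcal D_{T'}(S)$ adds the Hermitian degrees at $T'\setminus T$ to the cohomological degree.
- For $S\subset S'$, the functor $\mathcal D_T(S')\to\mathcal D_T(S)$ forgets $\mathrm{wt}_{ij}$ for $j\notin S$, and adds the block degree of such a $j$ to that of the next element of $S$. If there is no next element, we call the block *new*. Its degree is then added to the cohomological degree if $i\in T$, and to the Hermitian degree otherwise.

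With the convention that all differentials anticommute, these functors only coarsen gradings, so they commute strictly.

The *level* of a cohomology class in $\mathcal D_T(S)$ is its cohomological degree plus $\sum_{i\in T}\mathrm{wt}_{i,\max S}$. Here $\max\emptyset=0$ and $\mathrm{wt}_{i0}=0$. Levels define a $t$-structure. If $\max S'=\max S$, we call $S'\supset S$ a *linear refinement*; the second functor then preserves levels.

Define
$$\mathcal C(S)=\lim_{T\subset T'\subset I}\mathrm{Fil}^T\mathcal D_{T'}(S),$$
where the transition functors forget filtrations and enlarge $T'$. An object $M$ amounts to compatible objects $M_T\in\mathrm{Fil}^T\mathcal D_T(S)$. Put $uM=M_\emptyset$. We have exact functors $\mathcal C(S')\to\mathcal C(S)$, which we omit from the notation.

Say that $M$ has *weights $\ge\alpha$* if $\mathrm{Gr}_kM_T$ has levels $\le|k|-\alpha$ for all $T\neq\emptyset$ and all $k\in\mathbb Z^T$. Say that it has *weights $\le\alpha$* if these levels are $\ge|k|-\alpha$. Both conditions are stable under extensions, and $[1]$ raises weights by one. Call $M$ *pure* if it has weights $\ge0$ and $\le0$.

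**Lemma 2.2.** *Let $M$ have weights $\ge\alpha$ and $N$ weights $\le\alpha$. Then the fibre of $R\mathrm{Hom}(M,N)\to R\mathrm{Hom}(uM,uN)$ lies in degrees $\ge2$. In particular $\mathrm{Map}(M,N)\simeq\mathrm{Map}(uM,uN)$.*

*Proof.* The index category of the limit is a product of cospans, one for each $i$. So the fibre has a finite filtration indexed by the nonempty sets $T'$. The piece for $T'$ is the total fibre of the cube
$$T\mapsto R\mathrm{Hom}_{\mathrm{Fil}^T\mathcal D_{T'}(S)}(M_{T'},N_{T'}),\qquad T\subset T'.$$

By dévissage assume that $M_{T'}$ and $N_{T'}$ have single graded pieces $M'$ and $N'$, in indices $k$ and $l$. The vertex $T$ is $R\mathrm{Hom}(M',N')$ if $l_i\le k_i$ for all $i\in T$, and is zero otherwise.

If $l_i\le k_i$ for some $i\in T'$, the cube is constant in the direction $i$, and its total fibre vanishes. Otherwise the total fibre is $R\mathrm{Hom}(M',N')[-|T'|]$. By the hypothesis on levels, this lies in degrees $\ge|l|-|k|+|T'|\ge2$. ∎

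## 3. Complexes at the boundary

Until the end of §6, $G$ is $\mathbb Q$-simple, of $\mathbb Q$-rank $s$. Let $\mathfrak g=\mathfrak k\oplus\mathfrak x$ be the Cartan decomposition, with involution $\theta$. We recall the structure of the boundary from [BB, §3] and [AMRT, Ch. III].

To each standard maximal $\mathbb Q$-parabolic $Q_j$, $1\le j\le s$, is attached an $\mathfrak{sl}_2$-triple $(e_j,h_j,f_j)=\sum_i(e_{ij},h_{ij},f_{ij})$ with $f_j=-\theta e_j$. We have
$$\mathfrak q_j=(\mathfrak g_j\oplus\mathfrak c_j)\oplus\mathfrak v_j\oplus\mathfrak u_j,$$
and $h_j$ acts on the three summands by $0,1,2$. Here $\mathfrak g_j$ is the Lie algebra of the automorphism group of the boundary component, and $\mathfrak c_j$ is the complementary ideal of the Levi. Put $\mathfrak s_j=\mathfrak c_j\oplus\mathfrak v_j\oplus\mathfrak u_j$. The parabolic $\mathfrak q_j$ is maximal in each simple factor. For a suitable numbering the following hold.

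- **(B1)** $\mathfrak g_j$ and $K\cap Q_j$ centralize the triple, and $\mathrm{ad}\,e_j:\mathfrak c_j\cap\mathfrak x\to\mathfrak u_j$ is bijective.
- **(B2)** For $j<j'$, the difference of the two triples lies in $\mathfrak g_j$. It is the triple of the parabolic $\mathfrak q_{j'}\cap\mathfrak g_j$, whose Hermitian part is $\mathfrak g_{j'}$. Also $\mathfrak u_j\subset\mathfrak u_{j'}$ and $\mathfrak c_j\subset\mathfrak c_{j'}$.
- **(B3)** The triple $(e_{ij},h_{ij},f_{ij})$ gives a holomorphic map from the upper half plane to $X$ sending $\sqrt{-1}$ to $o$. So the element $\mu_i\in\mathfrak k_{\mathbb C}$ defining the Hodge degree $p_i$ is the corresponding element of $\mathfrak{sl}_2$ plus an element $\mu_{ij}$ centralizing the triple.

Up to compact factors, $\mathfrak g_j$ is the Lie algebra of a normal $\mathbb Q$-subgroup $G_j$ of the Levi quotient. This group has rank $s-j$ and is $\mathbb Q$-simple if $j<s$. Put $G_0=G$, $\mathfrak g_0=\mathfrak g$ and $e_0=h_0=0$.

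For $S=\{j_1<\dots<j_b\}$ let $P_S=\bigcap_{j\in S}Q_j$, with unipotent radical $N_S$ and Levi quotient $L_S$. Put $K_S=K\cap P_S$. Iterating (B2) gives
$$\mathfrak p_S=\mathfrak s^{(1)}\oplus\dots\oplus\mathfrak s^{(b)}\oplus\mathfrak g_{j_b}.$$
Here $\mathfrak s^{(a)}$ is the analogue of $\mathfrak s_j$ inside $\mathfrak g_{j_{a-1}}$, for the triple with $e^{(a)}=e_{j_a}-e_{j_{a-1}}$ and $h^{(a)}=h_{j_a}-h_{j_{a-1}}$. Each summand is a subalgebra normalizing the earlier ones.

For an $(\mathfrak l_S,K_S)$-module $\sigma$, put
$$C_S(\sigma)=C^\bullet(\mathfrak p_S,K_S;\sigma\otimes V)=C^\bullet(\mathfrak g,K;\mathrm{Ind}\,\sigma\otimes V),$$
with unnormalized induction. The decomposition of $\mathfrak p_S$ gives block degrees and a Hermitian degree in each factor. Let $\mathrm{wt}_{ij}$ be the eigenvalue of $-h_{ij}$ on $\Lambda(\mathfrak p_S/\mathfrak k_S)^*\otimes V$. The differential has the shape required in §2.2.

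The right-hand complex has filtrations $F_i,\bar F_i$ by type. As in [HZ], we replace them by their limits at the boundary. With $j=\max S$, put
$$F_i^S=\exp(-\sqrt{-1}\,e_{ij})F_i,\qquad\bar F_i^S=\exp(\sqrt{-1}\,e_{ij})\bar F_i.$$
This makes sense because $e_{ij}$ centralizes $K_S$ and kills $\sigma$. Let $V'$ be the tensor product of $V$ with the exterior algebra of the block directions. It is a finite-dimensional $\mathfrak g_j$-module.

**Lemma 3.1.** *$V'$ has a Hodge decomposition compatible with $\mathfrak g_j$, with $p_i+q_i=w_i(V)+\mathrm{wt}_{ij}$. Giving Hermitian forms their usual types, $F_i^S$ and $\bar F_i^S$ are the filtrations by type. The block differentials preserve types.*

*Proof.* By (B3) and the calculation in $\mathfrak{sl}_2$, the new filtrations on $\mathfrak g$ and $V$ are obtained by replacing $\pm\mu_i$ by $\pm\mu_{ij}-h_{ij}/2$. These operators have eigenvalues $0,\pm1$ on $\mathfrak g$. Hence, in the $i$-th factor, $\mu_{ij}$ acts by $0$ on $\mathfrak u_j$ and by $\pm\frac12$ on $\mathfrak v_j$. By (B1) it acts by $0$ on $\mathfrak c_j$.

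So $\mathfrak c_j$ has type $(0,0)$, $\mathfrak v_j$ has types $(-1,0)$ and $(0,-1)$, and $\mathfrak u_j$ has type $(-1,-1)$. The antiholomorphic tangent space is the image of $\mathfrak p_{S,\mathbb C}\cap F^0\mathfrak g$, so these types give the stated filtrations on forms. Finally, the actions of $\mu_{ij}$ and $h_{ij}$ on $V'$ commute with the block differentials. ∎

Define an $S$-complex $E_S(\sigma)$ as follows. In the $i$-th coordinate of $\Pi^I$, use the steps of $F_i^S$ and $\bar F_i^S$ at $f^p$ and $\bar f^q$, and the whole complex at $b_\pm$. At $b_0$, tensor with $\mathbb C[t_i,dt_i]$, where $dt_i$ has Hermitian degree one. The maps to $b_\pm$ set $t_i=\pm1$. The functor $E_S$ is exact.

For $S\subset S'$ there are natural isomorphisms of $S$-complexes
$$E_S(\mathrm{Ind}_{S'}^S\sigma)\cong E_{S'}(\sigma).\tag{3.1}$$
To define them, put $\epsilon_i=e_{i,\max S'}-e_{i,\max S}$, and follow Shapiro's isomorphism by
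$$\prod_i\exp\big(-\sqrt{-1}\,[d,t_i\iota_{\epsilon_i}]\big).$$
At $t_i=\pm1$ this carries $F^S_i,\bar F_i^S$ to $F_i^{S'},\bar F_i^{S'}$. It preserves the $S$-gradings because $\epsilon_i\in\mathfrak g_{\max S}$. The $e_{ij}$ commute, so the isomorphisms (3.1) are strictly transitive.

**Lemma 3.2.** *Suppose that $\sigma$ is a direct sum of irreducible unitary $\mathfrak g_j$-modules. Then $E_S(\sigma)$ has a functorial pure lift $\tilde E_S(\sigma)\in\mathcal C(S)$. The object $\mathrm{Gr}_k\tilde E_S(\sigma)_T$ is given by the cochains which, at each $i\in T$, are harmonic in the Hermitian direction and of Hermitian degree $k_i-\mathrm{wt}_{ij}$. These cochains form a direct summand, which is exact in $\sigma$.*

*Proof.* Let $W^i_k$ be the canonical truncation $\tau_{\le k-\mathrm{wt}_{ij}}$ for the $i$-th Hermitian differential. For $T\subset T'$, filter by the intersections of the $W^i$, $i\in T$. This defines an object of $\mathcal C(S)$.

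Ignoring the block differentials, the complex at each vertex is a summand of a sum of tensor products over $i$. So the graded pieces can be computed one factor at a time.

By Kuga's lemma, the $i$-th Hermitian Laplacian is a difference of two Casimir operators. It acts semisimply, commutes with all differentials and preserves types. On its kernel the $i$-th Hermitian differential of $C_S(\sigma)$ vanishes [BW, II.2–3]. The other eigenspaces are filtered acyclic for $F_i^S$ and $\bar F_i^S$, by Lemma 3.1 and the Kähler identities [Z]. ∎

## 4. The local inequality

Inequalities of the following kind occur in the work on Zucker's conjecture [SS], [LR]. We give a short proof of the version we need.

In this section $\mathfrak g$ is a simple Hermitian Lie algebra, with a maximal parabolic $\mathfrak s\oplus\mathfrak g'$ and triple $(e,h,f)$ as in §3. Write
$$\mathfrak s=\mathfrak c\oplus\mathfrak n,\qquad\mathfrak n=\mathfrak v\oplus\mathfrak u,\qquad\mathfrak c=\mathbb Rh\oplus\mathfrak c^0,\qquad c=\dim\mathfrak u+\tfrac12\dim\mathfrak v,$$
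where $\mathfrak c^0$ is orthogonal to $h$.

**Lemma 4.1.** *Let $\sigma$ be an irreducible unitary $(\mathfrak c^0,\mathfrak c\cap\mathfrak k)$-module on which $h$ acts by a real number $c+t$. Let $V$ be a finite-dimensional $\mathfrak g$-module. Suppose that $H^n(\mathfrak s,\mathfrak c\cap\mathfrak k;\sigma\otimes V)$ is nonzero in weight $w$. Then $w=c+t$, and $n$ lies in the closed interval with endpoints $c$ and $w$.*

*Proof.* The element $h$ acts trivially on cohomology, which gives $w=c+t$.

Assume $V$ irreducible, and let $\Omega_0$ and $\Omega'$ be the Casimir operators of $\mathfrak c^0$ and $\mathfrak g'$ on $\Lambda\mathfrak n^*\otimes V$. Kostant's Laplacian for $\mathfrak n$ [Ko, Thm. 5.7] and Kuga's Laplacian for $\mathfrak c^0$ [BW, II.2] are
$$2\square=\text{const}-\Omega_0-\Omega'-\frac{(\mathrm{wt}-c)^2}{|h|^2},\qquad\Delta=\Omega_0-\text{const}.$$
Both are nonnegative on all cochains. Hence the operator
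$$\Omega'+(\mathrm{wt}-c)^2/|h|^2\tag{4.1}$$
is bounded above by a constant, which it attains on the cochains killed by $\square$ and $\Delta$. By the Hochschild–Serre spectral sequence, our hypothesis provides such a cochain $\alpha\ne0$ of degree $n$ and weight $w$.

Define an automorphism $\varsigma$ of the graded space of cochains. On $\mathfrak s/(\mathfrak c\cap\mathfrak k)=(\mathfrak c\cap\mathfrak x)\oplus\mathfrak v\oplus\mathfrak u$, exchange the first and last summands by (B1). On $V$, act by the Weyl element of the triple.

By (B1), $\varsigma$ is well defined and commutes with $\Omega'$. One-forms in the three directions have weights $0,1,2$, and the Weyl element reverses the weights of $V$. So $\varsigma\alpha$ has weight $2n-w$, and it has the same $\Omega'$-eigenvalue as $\alpha$. Since $\alpha$ maximizes (4.1), we get $|2n-w-c|\le|w-c|$, which is the assertion. ∎

## 5. Exponents of automorphic forms

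The combinatorics in this section is that of Langlands' lemma, as used in [Fr] and [GHM].

Let $L$ be a connected reductive $\mathbb Q$-group. Let $\Sigma$ be a finite set of pairs $z=(P_z,\nu_z)$, with $P_z$ a standard parabolic and $\nu_z\in(\mathfrak a_{P_z}^L)^*$. Assume that $\Sigma$ is closed under restriction to larger parabolics, and write $y\le z$ if $y$ is a restriction of $z$. The least element is $0=(L,0)$. Put $\operatorname{rk}z=\dim\mathfrak a^L_{P_z}$.

For $z\ge y$, expand $\nu_z-\nu_y$ in the simple roots of $P_z$ in the Levi of $P_y$. Let $Z_y$ be the set of $z\ge y$ for which all coefficients are $\le0$. Let $Z_y^>$ be the set for which all are $>0$. Both contain $y$.

Let $M$ be a diagram on $\Sigma$ in a $\mathbb C$-linear stable category. The weighted limit $\{\Phi,M\}$ is exact and contravariant in the weight $\Phi:\Sigma\to\mathrm{Perf}(\mathbb C)$, and $\{1_{\ge z},M\}=M_z$. For convex $Z\subset\Sigma$ put $M(Z)=\{1_Z,M\}$. If $Z$ is upward closed, this is the limit over $Z$. If $U$ is upward closed in $Z$, there is a triangle
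$$M(Z\setminus U)\to M(Z)\to M(U).$$
Let $\check C(Z)$ be the Čech complex with terms $M_z[-\operatorname{rk}z]$, $z\in Z$. It is also a weighted limit.

**Lemma 5.1.**

- (a) $\check C(Z_y^>)\simeq M(Z_y)[-\operatorname{rk}y]$.
- (b) *$M(\Sigma\setminus Z_0)$ is an iterated extension of the $M(Z_y)$ with $y\ne0$ and $\nu_y$ strictly dominant.*
- (c) *$M(Z_0\setminus\{0\})$ is an iterated extension of the $M(Z_y)[1-\operatorname{rk}y]$ with $y\neq0$ and $-\nu_y$ dominant.*

*Parts (b) and (c) involve only the restriction of $M$ to $\Sigma\setminus\{0\}$.*

*Proof.* (a) Compare the two weights at $z\ge y$. The elements of $Z_y^>$ below $z$ form the Boolean lattice on the roots with positive coefficient in $\nu_z-\nu_y$. Its chain complex is acyclic unless $z\in Z_y$. In the same way $\check C(\Sigma)\simeq M(\{0\})$.

(b) Let $\nu_z^+$ be the point of the closed dominant cone nearest to $\nu_z$. By Langlands' lemma, $z\in Z_y$ for a unique $y$ with $\nu_y$ strictly dominant, and then $\nu_y=\nu_z^+$. If $z\le z'$, the dominant cone for $z$ is a face of the one for $z'$. So $|\nu_z^+|\le|\nu_{z'}^+|$, with equality only if $\nu_z^+=\nu_{z'}^+$. Now filter by the upward closed sets $\{|\nu^+|\ge\text{const}\}$.

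(c) Apply the same partition and filtration to $\varepsilon\rho_{P_z}-\nu_z$, for small $\varepsilon>0$. The pieces are now the sets $Z_y^>$ with $-\nu_y$ dominant. By (a),
$$M(Z_0\setminus\{0\})\simeq\mathrm{cone}\big(\check C(\Sigma)\to\check C(Z_0^>)\big)=\check C(\Sigma\setminus Z_0^>)[1].$$
Filter the last complex by these pieces and apply (a) again. ∎

Now fix a congruence subgroup $\Delta$ of $L$. Fix a finite set of infinitesimal characters which give only real exponents and agree on $\mathfrak a_L$, and let $\Sigma$ contain all these exponents. Let $A_z$ be the space of automorphic forms with these generalized infinitesimal characters and normalized exponent $\nu_z$ on $\coprod_P\Delta_PN_P(\mathbb R)\backslash L(\mathbb R)$. Here $P$ runs over the rational conjugates of $P_z$ modulo $\Delta$. Constant terms make $A$ a diagram of modules.

**Proposition 5.2** (after Franke).

- (i) *$A(Z_0)$ is concentrated in degree zero.*
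- (ii) *Up to a twist by a character, $A(Z_0)=J\otimes\mathbb C[\mathfrak a_L]$, where $\mathfrak a_L$ acts trivially on $J$, and $J$ is a union of modules of finite length with unitary constituents.*
- (iii) *If $L$ is semisimple of Hermitian type and the infinitesimal characters are regular integral, then $A(Z_0)$ consists of square-integrable forms.*

*Proof.* (i) By induction on the rank, $A(Z_y)$ lies in degree zero for $y\ne0$. By Lemma 5.1(b), so does $A(\Sigma\setminus Z_0)$. We must show that $A_0$ surjects onto it.

Let $\nu_y$ be strictly dominant and $\varphi\in A(Z_y)$. By descending induction on $|\nu_y|$, it suffices to find $f\in A_0$ with $f_y=\varphi$, and with $f_z=0$ whenever $z\notin Z_y$ and $|\nu_z^+|\ge|\nu_y|$.

As in [Fr, §6], take for $f$ the constant Laurent coefficient at $0$, along a generic line, of the Eisenstein series of $\varphi$. For its continuation and constant terms in this generality see [BL]. In the constant term along $P$, the term of a shortest double coset representative $w$ has exponents $w\nu_y$ minus a nonnegative combination of positive roots, restricted to $\mathfrak a_P$. Such an exponent $\nu$ satisfies $|\nu^+|^2\le\langle\nu^+,w\nu_y\rangle$. Hence $|\nu^+|<|\nu_y|$ unless $w=1$ and $P\subset P_y$. In that case the term is the constant term of $\varphi$, whose exponents lie in $Z_y$.

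(ii) By (i), $A(Z_0)$ consists of the forms all of whose exponents have $\nu^+=0$. This is the bottom step of Franke's filtration. By [Fr, Thms. 13, 14], $J$ is therefore the sum of the discrete spectrum and of quotients of modules $\mathrm{Ind}_P^L(\pi\otimes\mathbb C[\mathfrak a_P^L])$. Here $P$ is proper, $\pi$ is unitary and the induction is normalized. This gives (ii).

(iii) We show that no proper $P$ occurs, following [BC]. Choose a fundamental Cartan subalgebra $\mathfrak h$ of the Levi of $P$, with a $\theta$-stable positive system. Unitarity of $\pi$ implies that its dominant infinitesimal character is fixed by $\theta$. This character is regular for $L$, so $\mathfrak h$ has no real roots in $L$. Thus $\mathfrak h$ is fundamental in $L$, hence compact. But it contains $\mathfrak a_P\ne0$. ∎

## 6. Proof of Theorem A

### 6.1. The automorphic system

The space
$$\Gamma\backslash\{g\in G(\mathbb R):gP_Sg^{-1}\text{ is rational}\}/N_S(\mathbb R)$$
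is a finite disjoint union of arithmetic quotients of $L_S(\mathbb R)$. Let $A_S$ be the module of automorphic forms on it whose generalized infinitesimal character, after induction to $G$, is that of a constituent of $V^\vee$. Franke's theorem [Fr, Thm. 18] says that $C_\emptyset(A_\emptyset)$ computes $R\Gamma(Y,V_{\mathbb C})$.

The generalized eigenvalues of $h_{ij}$, $j\in S$, on $A_S$ are real. Moreover,
$$h_{ij}\text{ acts on }A_S\text{ as }h_j/|I|.\tag{6.1}$$
Indeed, $G$ is a restriction of scalars from a totally real field. By Dirichlet's unit theorem, $h_{ij}-h_{i'j}$ acts through a compact torus. Having real eigenvalues, it acts by zero.

Let $\mathfrak a_S$ be the span of the $h_j$, $j\in S$. Let $\mathcal P$ be the finite poset of pairs $x=(S,\lambda)$, where $\lambda\in\mathfrak a_S^*$ is the restriction of a Weyl conjugate of one of our infinitesimal characters. Let $A_x\subset A_S$ be the part with normalized exponent $\lambda$.

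A *system* is a family of objects $M_x$, in categories attached to the sets $S_x$, with coherent maps $M_x\to M_y$ for $x\le y$. Formally, it is a section of the associated Cartesian fibration over $\mathcal P$. Put
$$B_x=\lim_{y>x}M_y,\qquad M_x^!=\mathrm{fib}(M_x\to B_x).$$
We use two standard facts. Extending a system from an upward closed set to one more element $x$ means giving $M_x\to B_x$. And $R\mathrm{Hom}(M,N)$ has a finite filtration with graded pieces $R\mathrm{Hom}(M_x,N_x^!)$.

By (3.1), constant terms make $x\mapsto E_{S_x}(A_x)$ a system $E$ in the categories $\mathcal D_\emptyset(S_x)$.

Fix $x=(S,\lambda)$ and put $j=\max S$. Let $\mathcal P_x$ be the set of $y\ge x$ such that every element of $S_y\setminus S$ exceeds $j$. Write the exponent of $y$ as $\lambda+\nu_y$. Then $\mathcal P_x$ is a poset $\Sigma$ for the group $G_j$. We denote its subsets $Z_y$ by $Z_y^x$.

The group $L_S$ is an almost direct product of $G_j$ and a reductive group $L'$. Each of our arithmetic subgroups contains, with finite index, a normal product of congruence subgroups. Automorphic forms on a product are finite sums of products. This proves:

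**(P)** *The diagram $y\mapsto\mathrm{Ind}A_y$ on $\mathcal P_x$ is a direct summand of a sum of diagrams for $G_j$, each tensored with a space of automorphic forms on $L'$.*

So Proposition 5.2, for the Levi subgroups of $G_j$, applies to this diagram. In particular $A(Z_y^x)$ is a module $J_y^x\subset A_y$. We have $J_y^x\subset J_y^y$. By Proposition 5.2(iii), these modules satisfy the hypothesis of Lemma 3.2.

A lift $M$ of $E$ to the categories $\mathcal C(S_x)$ is *admissible* if $M(Z_x^x)$ is pure for all $x$.

### 6.2. The weight estimates

**Proposition 6.1.** *Let $M$ be an admissible lift over $\{y>x\}$, and let $y\in\mathcal P_x\setminus\{x\}$. In $\mathcal C(S_x)$, the object $M(Z_y^x)$ has weights $\ge1$ if $\nu_y$ is dominant, and weights $\le0$ if $-\nu_y$ is dominant.*

*Proof.* We first show that $M(Z_y^x)\simeq\tilde E_{S_y}(J_y^x)$ in $\mathcal C(S_y)$. Compute it by Lemma 5.1(a). The indices below and above $\max S_y$ belong to different factors of $L_{S_y}$, so the positivity conditions on them are independent. Hence $M(Z_y^x)$ is a Čech complex of pure objects $M(Z_{y'}^{y'})$, for certain linear refinements $y'$ of $y$.

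By Lemma 2.2, this diagram of pure objects is obtained by applying $\tilde E_{S_y}$ to the modules $\mathrm{Ind}J^{y'}_{y'}$. Their Čech complex resolves $J_y^x$. The exactness in Lemma 3.2 gives the claim.

Now fix $T\ne\emptyset$ and pass to $\mathcal C(S_x)$. By Lemma 3.2, $\mathrm{Gr}_k$ is a summand of a sum of complexes
$$C^\bullet(\mathfrak s_T,\mathfrak s_T\cap\mathfrak k;J_y^x\otimes V'').$$
Here $\mathfrak s_T$ is the sum of the new blocks in the factors $i\in T$, and $V''$ is a finite-dimensional $\mathfrak g_j$-module. Put
$$w=\sum_{i\in T}(\mathrm{wt}_{i,\max S_y}-\mathrm{wt}_{ij}).$$
A class of degree $n$ in this complex has level $|k|+n-w$. So we must prove $n\le w-1$ in the dominant case and $n\ge w$ in the other.

By Proposition 5.2(ii), the constituents of $J_y^x$ restrict to sums of tensor products of modules as in Lemma 4.1, one for each new block and each $i\in T$. By (6.1), the parameter of the block $a$ is $t=\nu_y(h^{(a)})/|I|$. The element $h^{(a)}$ is a positive multiple of the coroot of $e^{(a)}$, which is a positive root vector. Thus all $t\ge0$ in the dominant case, and all $t\le0$ in the other.

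Take cohomology one block at a time, in increasing order. Each step produces a finite-dimensional module over the next Hermitian algebra, so Lemma 4.1 applies at every step. Summing gives $n\le w$ in the dominant case and $n\ge w$ in the other. These bounds pass to extensions and increasing unions. So they hold for $J_y^x$ and its submodules.

It remains to gain one degree in the dominant case. Choose $i\in T$ and a new block $a$. Let $\eta$ be the nilpotent part of the action on $J_y^x$ of the $i$-th component of $h^{(a)}$. It is surjective, by Proposition 5.2(ii) and (6.1). It acts by zero on cohomology, by Cartan's formula. So $H^n$ for $J_y^x$ embeds in $H^{n+1}$ for $\ker\eta$, preserving weights. Hence $n+1\le w$. ∎

### 6.3. Existence and uniqueness

**Theorem 6.2.** *The system $E$ has an admissible lift. For any admissible lift, $M_x$ has weights $\ge0$ and $M_x^!$ has weights $\le0$. For admissible lifts $M,N$ of two automorphic systems, $\mathrm{Map}(M,N)\simeq\mathrm{Map}(uM,uN)$.*

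*Proof.* We use descending induction on $x$. Suppose that $M$ is constructed on an upward closed set containing all $y>x$, and that the weight bounds hold there. Put
$$C^+=M(\mathcal P_x\setminus Z_x^x),\qquad C^-=\mathrm{fib}(B_x\to C^+).$$
By Lemma 5.1(b) and Proposition 6.1, $C^+$ has weights $\ge1$.

The object $C^-$ has weights $\le0$. To see this, factor the map as
$$B_x\to M(\mathcal P_x\setminus\{x\})\to C^+.$$
The poset $\mathcal P_x\setminus\{x\}$ is initial among the $y>x$ that are not linear refinements of $x$. So the first fibre is an iterated extension of the $M_y^!$ for linear refinements $y$, and these have weights $\le0$. The second fibre is $M(Z_x^x\setminus\{x\})$. It has weights $\le0$ by Lemma 5.1(c) and Proposition 6.1.

For any admissible extension to $x$ there are triangles
$$M(Z_x^x)\to M_x\to C^+,\qquad M_x^!\to M(Z_x^x)\to C^-.$$
They give the weight bounds at $x$.

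To construct an extension, put $D=\tilde E_{S_x}(J_x^x)$ and consider the triangle
$$uD\to E_x\to uC^+\to uD[1].$$
Both $C^+$ and $D[1]$ satisfy Lemma 2.2 with $\alpha=1$, so the last map lifts. Let $M_x$ be the fibre of the lift. It has weights $\ge0$, and $uM_x\simeq E_x$ over $uC^+$.

We must still lift $E_x\to uB_x$ to a map $M_x\to B_x$ over $C^+$. The obstruction lies in $H^1$ of the fibre of
$$R\mathrm{Hom}(M_x,C^-)\to R\mathrm{Hom}(uM_x,uC^-).$$
This group vanishes by Lemma 2.2. The extended system has $M(Z_x^x)\simeq D$, so it is admissible.

For the last assertion, apply Lemma 2.2 to each graded piece $R\mathrm{Hom}(M_x,N_x^!)$. ∎

*Proof of Theorem A.* Let $0$ be the least element of $\mathcal P$, and consider $(M_0)_I\in\mathrm{Fil}^ID^b(\mathcal Z)$. By Lemma 5.1(b) and the proof of Proposition 6.1, it is an iterated extension of the objects $\tilde E_{S_y}(J_y^0)_I$.

By Lemmas 3.1 and 3.2, $\mathrm{Gr}_k$ of such an object is a complex graded by types $(p,q)$ with $p+q=k+w(V)$. Its cohomology is finite-dimensional. Indeed, its terms are Artinian over the centre of $U(\mathfrak l_{S_y})$ by Harish-Chandra's finiteness theorem. Its cohomology is a summand of $H^\bullet(\mathfrak p_{S_y},K_{S_y};J_y^0\otimes V)$, which an ideal of finite codimension kills by Wigner's lemma.

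By Lemma 2.1, $(M_0)_I$ therefore defines an object of $D^b(\mathrm{MHS}_{\mathbb C}^I)$, after shifting $W$ by $w(V)$.

By Theorem 6.2, admissible lifts form a contractible space, and maps of automorphic systems lift uniquely. This gives canonicity and (1). Complex conjugation, with $t_i\mapsto-t_i$, is an antilinear involution of $E$. It lifts coherently for the same reason, and Galois descent gives an object of $D^b(\mathrm{MHS}^I)$.

Property (2) holds because $F_i^\emptyset=F_i$. Property (3) is given by the map $\tilde E_\emptyset(J_0^0)\to M_0$, whose source computes $L^2$-cohomology [BC].

If $G$ is not $\mathbb Q$-simple, choose a normal subgroup $\Gamma'\subset\Gamma$ that is a product of congruence subgroups of the simple factors. Write $V_{\mathbb C}$ as a sum of exterior tensor products, take the corresponding products of the lifts, and then take $\Gamma/\Gamma'$-invariants. By functoriality, the result is independent of the choices and compatible with conjugation. ∎

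## 7. Proof of Theorem B

Let $\bar Y$ be a smooth projective toroidal compactification with normal crossings boundary. Su [Su] proves that the Dolbeault complex of automorphic forms computes the cohomology of the canonical extension of any automorphic vector bundle to $\bar Y$. The comparison is given by inclusion into a resolution by forms of moderate growth. Applied to the graded pieces of the logarithmic de Rham complex, this identifies the two Hodge filtrations.

A bijective morphism of mixed Hodge structures is an isomorphism. So it remains to prove
$$W_k^{\rm Del}H^n\subset W_kH^n.\tag{7.1}$$
By the Künneth formula we may assume that $G$ is $\mathbb Q$-simple. We may also write $k=n+m$ with $m\ge0$.

### Step 1. The total weight filtration is a truncation

Add up all gradings over $i$, and replace $\mathcal Z$ by vector spaces. This turns $\mathcal D_I(S)$ into a category $\mathcal D(S)$. Consider systems $\mathsf E$ in these categories, indexed by the subsets $S$ of $\{1,\dots,s\}$.

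Glue the level $t$-structures [BBD, 1.4.10]. Thus $\mathsf E$ is $\le k$ if all $\mathsf E_S$ have levels $\le k$, and $\mathsf E$ is $>k$ if all $\mathsf E_S^!$ have levels $>k$. The truncation satisfies
$$(\tau_{\le k}\mathsf E)_\emptyset=\tau_{\le k}\Big(\mathsf E_\emptyset\times_{\lim_{S\ne\emptyset}\mathsf E_S}\lim_{S\neq\emptyset}(\tau_{\le k}\mathsf E)_S\Big).\tag{7.2}$$
It also commutes with restriction to the sets $S\cup S'$ with $S'\subset(\max S,s]$, for fixed $S$. This holds because linear refinements preserve levels.

Let $\mathsf A$ be the system given by $C_S$ applied to all automorphic forms. It has the system $S\mapsto C_S(A_S)$ as a summand, and this summand carries all the cohomology at $\emptyset$.

We obtain this summand from $M_I$ by evaluating at $(b_0,\dots,b_0)$, setting $t_i=0$ and summing over exponents. The bounds in Theorem 6.2 say that its total weight filtration is $\tau_{\le k}$. Hence
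$$W_kH^n=\text{the image of }H^n\big((\tau_{\le k}\mathsf A)_\emptyset\big).\tag{7.3}$$

### Step 2. Enlarging the system

Let $Y_S=\coprod_P\Gamma_P\backslash X$, where $P$ runs over the rational conjugates of $P_S$ modulo $\Gamma$. The gradings on $\Lambda(\mathfrak p_S/\mathfrak k_S)^*\otimes V$ give invariant gradings on $V$-valued forms on $Y_S$.

Call a compactly supported, smooth, $N_P(\mathbb R)$-invariant, $V^\vee$-valued form on $Y_S$ a *test form*. Let $\mathsf B_S$ be the algebraic dual of the complex of test forms. The transition maps are dual to pushforward. Integration gives a map of systems $\mathsf A\to\mathsf B$. We claim that (7.3) also holds for $\mathsf B$.

We prove a version with parameters. For a manifold $U$, define $\mathsf B^U$ using compactly supported smooth families over $U$, and let $D(U)$ be the algebraic dual of $C_c^\infty(U)$. We show that for all $V$, $U$, $S$ and $k\le\infty$, the map
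$$D(U)\otimes(\tau_{\le k}\mathsf A)_S\to(\tau_{\le k}\mathsf B^U)_S\tag{7.4}$$
is a quasi-isomorphism of total complexes.

For $S=\emptyset$ and $k=\infty$, this follows from Franke's theorem, Poincaré duality and the Künneth formula. That case holds for any reductive group, and it settles rank zero. We use induction on the rank.

Let $S\neq\emptyset$ and $j=\max S$. Restrict both systems to the sets $S\cup S'$ with $S'\subset(j,s]$. As in (P), after passing to a finite cover they decompose according to the irreducible $G_j$-modules $V''$.

- The summand of $\mathsf A$ is $\Lambda\otimes\mathsf A(G_j,V'')$. Here $\Lambda$ is the automorphic de Rham complex of the locally symmetric space $Y'$ of $L'$, with coefficients in $\mathrm{Hom}_{G_j}(V'',C^\bullet(\mathfrak n_S,V))$.
- The summand of $\mathsf B^U$ is, in each block degree, a summand of a sum of copies of $\mathsf B^{U\times Y'}(G_j,V'')$.

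Truncation is computed separately in each block degree. By induction, (7.4) is therefore the tensor product of a truncation of $\mathsf A(G_j,V'')$ with the map (7.4) for $L'$, taken with $S=\emptyset$ and $k=\infty$. So it is a quasi-isomorphism. The case $S=\emptyset$ now follows from (7.2).

### Step 3. A criterion

For $j\in S$, let $w_j$ be $\mathrm{wt}_j$ minus the sum of the block degrees up to $j$. On one-forms, $w_j$ is $+1$ along $\mathfrak u_j$, $-1$ along $\mathfrak c_j$, and $0$ in the other directions. No differential raises $w_j$.

For $S=\{j_1<\dots<j_b\}$, let $q_S$ be the quotient that keeps the components with
$$w_{j_a}\ge m+a\qquad(1\le a\le b).$$
These conditions become stronger as $S$ grows. So the total complexes of the $q_S\mathsf E_S$ form a cube. Let $\mathcal W(\mathsf E)$ be its total fibre and $\mathcal Q(\mathsf E)$ its limit over $S\neq\emptyset$. There is a triangle
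$$\mathcal W(\mathsf E)\to\mathsf E_\emptyset\to\mathcal Q(\mathsf E).$$

*A class in $H^n(\mathsf E_\emptyset)$ that vanishes in $\mathcal Q(\mathsf E)$ comes from $\tau_{\le k}\mathsf E$.*

To prove this, it suffices to show $H^n\mathcal W(\mathsf E)=0$ when $\mathsf E$ is $>k$. Such a system is an iterated extension of systems equal to $N$ for $S\subset S_0$ and zero elsewhere, where $N=\mathsf E^!_{S_0}$ has levels $>k$.

If $S_0=\emptyset$, then $\mathcal W=N$ lies in degrees $>k\ge n$. Otherwise, first take the fibre in the direction $j=\max S_0$. This shows that $\mathcal W$ is built from complexes $N'[-|S'|]$, where $S'\subset S_0\setminus\{j\}$ and $N'$ is a graded piece of $N$ with $w_j\le m+|S'|$. Such an $N'$ lies in total degrees $>k-w_j$. So $\mathcal W$ lies in degrees $>n$.

### Step 4. Logarithmic forms satisfy the criterion

First let $V$ be constant. A class in $W^{\rm Del}_{n+m}H^n$ is represented by a closed form $\omega$ which, locally on $\bar Y$, is a sum of smooth forms wedged with at most $m$ factors $dq/q$ [D1, §3]. We show that $\omega$ vanishes in $H^n\mathcal Q(\mathsf B)$.

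For $\tau\in\mathbb R^S$ let $\delta_\tau$ be the geodesic action on $Y_S$. For $P=P_S$ it is
$$\delta_\tau(p\cdot o)=p\exp\Big(\sum\tau_jh_j\Big)\cdot o.$$
Let $c_R(S)$ be the fibre integral of $\delta^*\omega$ over the simplex $\{\tau\ge0,\ \sum\tau_j=R\}$. By Stokes' theorem on the solid simplices, the $c_R(S)$, with suitable signs, form a cocycle of $\mathcal Q(\mathsf B)$ cohomologous to $\omega$.

The complex $\mathcal Q(\mathsf B)$ is the algebraic dual of a complex of test forms. So it suffices to show that $q_Sc_R(S)\to0$ in $L^1_{\rm loc}$ as $R\to\infty$.

The fibre integral contracts with $h^{(2)},\dots,h^{(b)}$, which raises $w_{j_a}$ by $a-1$. Hence only the components of $\delta_\tau^*\omega$ with all $w_j>m$ contribute to $q_Sc_R(S)$. Put $\kappa_a=e^{2\tau_{j_a}}\ge1$. We will prove, for compact $\Omega\subset X$,
$$\int_\Omega\big|(\delta_\tau^*\omega)_{(w_j)}\big|\ll\prod_a\kappa_a^{\,m-w_{j_a}}.\tag{7.5}$$
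This bounds $q_Sc_R(S)$ by a constant times $R^{b-1}e^{-2R}$, as required. After conjugating $\Gamma$ we may assume $P=P_S$.

*The flow in coordinates.* Put $\varrho_a=\kappa_a\cdots\kappa_b$ and $\varrho_{b+1}=1$. Write $\mathfrak u^a=\mathfrak u_{j_a}$ and $\mathfrak u=\mathfrak u^b$. Define $\Phi_\tau:X\to\mathfrak u$ by
$$\Phi_\tau(p\cdot o)=\sum_a\varrho_a\mathrm{Ad}(p)e^{(a)}.$$
Realize $X$ as a Siegel domain with coordinates $(z,\zeta)$, where $z\in\mathfrak u_{\mathbb C}$. The calculation in $\mathrm{SL}_2^b$, together with $P$-equivariance, gives
$$\delta_\tau(z,\zeta)=\big(z+\sqrt{-1}(\Phi_\tau-\Phi_0),\ \zeta\big).$$

Call a homogeneous tangent vector *linear of index $a$* if $a$ is least such that it lies in $\mathfrak c_{j_a}$. By (B1) and (B2), $d\Phi_\tau=\varrho_a\,d\Phi_0$ on such vectors, and $d\Phi_\tau=0$ on the homogeneous vectors that are not linear. The vectors of index $a$ span a space of dimension $\dim\mathfrak u^a/\mathfrak u^{a-1}$, and $d\Phi_0$ maps the span of all linear vectors isomorphically onto $\mathfrak u$.

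So $\Phi_\tau$ is the submersion $\Phi_0$ followed by a diffeomorphism of its image with Jacobian $\prod\varrho_a^{\dim\mathfrak u^a/\mathfrak u^{a-1}}$. The set $\Phi_\tau(\Omega)$ lies in a box with sides comparable to $\varrho_a$ along a fixed complement of $\mathfrak u^{a-1}$ in $\mathfrak u^a$. Thus the pushforward of the measure on $\Omega$ is bounded by a constant times the normalized Lebesgue measure of the box.

Suppose that a finite set of linear forms $\ell_\gamma$ has rank $r_a$ on $\mathfrak u^a$. Integrating first along $r_a-r_{a-1}$ suitable directions in each complement gives
$$\int_\Omega\prod_\gamma e^{-|\ell_\gamma(\Phi_\tau)|}\ll\prod_a\varrho_a^{-(r_a-r_{a-1})}=\prod_a\kappa_a^{-r_a}.\tag{7.6}$$

*The form in coordinates.* We have
$$\Phi_\tau-\Phi_0=\sum_a(\varrho_a-\varrho_{a+1})\mathrm{Ad}(p)e_{j_a}.$$
On $\Omega$, each $\mathrm{Ad}(p)e_{j_a}$ stays in a compact subset of the open cone attached to $Q_{j_a}$. So $\Phi_\tau-\Phi_0$ stays in a fixed rational polyhedral cone, which is covered by finitely many cones of the fan. Hence $\delta_\tau\Omega$ stays in compact subsets of finitely many toric charts.

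Such a chart has coordinates $\zeta$ and $q_\gamma=e^{2\pi\sqrt{-1}\ell_\gamma(z)}$, and on the relevant set $|q_\gamma|\ll e^{-|\ell_\gamma(\Phi_\tau)|}$. In the chart, $\omega$ is a sum of monomials with bounded coefficients. The factors of a monomial are:

- forms $d\zeta$ and $d\bar\zeta$;
- at most $m$ forms $d\ell_\gamma(z)$;
- *damped* forms $q_\gamma\,d\ell_\gamma(z)$ and $\bar q_\gamma\,d\ell_\gamma(\bar z)$.

Evaluate the pullback of a monomial on homogeneous vectors, of which $n_a$ lie in $\mathfrak u^a$ and $n'_a$ lie in $\mathfrak c_{j_a}$. Thus $w_{j_a}=n_a-n_a'$.

The map $d\delta_\tau$ stretches a linear vector of index $a$ by $O(\varrho_a)$, and any other homogeneous vector by $O(1)$. This contributes a factor $O(\prod\kappa_a^{n_a'})$. It fixes the vectors in $\mathfrak u$, on which $d\zeta$ and $d\bar\zeta$ vanish. So the value is zero unless the $\ell_\gamma$ of the damped factors have rank $r_a\ge n_a-m$ on $\mathfrak u^a$.

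Now (7.6) gives (7.5). Steps 2 and 3 then give (7.1) for constant $V$.

*Coefficients of Kuga type.* Both filtrations are functorial in $V$, so it suffices to treat $V=\Lambda^lH^\vee$. Represent the class by a logarithmic $(n+l)$-form, with at most $m$ factors $dq/q$, on a toroidal compactification [P] of the abelian scheme $(\Gamma\ltimes H_{\mathbb Z})\backslash(X\times H_{\mathbb R})$. The $V$-valued form $\omega$ is the fibrewise average of its component of fibre degree $l$.

Run the same estimate on $X\times H_{\mathbb R}$, with $P\ltimes H$ in place of $P$. The operator $h_j$ has eigenspaces $H_{-1},H_0,H_1$, and $e_j$ maps $H_{-1}$ isomorphically onto $H_1$. The torus directions of the compactification are now $\mathfrak u_j\oplus H_1$, and the linear directions are $\mathfrak c_j\oplus H_{-1}$. So (B1) and (B2) persist in the form used above.

The duals of $H_1$ and $H_{-1}$ have weights $+1$ and $-1$. Hence $w_j$ is again the number of torus directions minus the number of linear directions. The formulas for $\Phi_\tau$ and $\delta_\tau$ are unchanged, and so is the proof of (7.5). This proves (7.1), and Theorem B. ∎
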